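# Nonlinear stability of spiral waves in the complex Ginzburg–Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for small nonzero twist the one-armed Archimedean spiral wave of the complex Ginzburg–Landau equation on $\mathbb R^2$ is nonlinearly stable, and that the multi-armed spirals are nonlinearly unstable. This confirms a prediction made by Hagan in 1982. Stability holds against all small bounded perturbations, with no localization and no spectral hypothesis. We also prove that spectral stability of a spiral implies its nonlinear stability, whatever the size of the twist.

## 1. Introduction

Consider
$$A_t=(1+i\alpha)\Delta A+A-(1+i\beta)|A|^2A,\qquad x\in\mathbb R^2,\qquad 1+\alpha\beta>0. \tag{1.1}$$
The *twist* is $q=(\beta-\alpha)/(1+\alpha\beta)$. By complex conjugation we may assume $q\ge 0$. Note that $1-\alpha q>0$ and
$$(1+i\alpha)(1+iq)=(1-\alpha q)(1+i\beta). \tag{1.2}$$
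For $0\le k<1$, rescaling $t,x,A$ and factoring out a uniform oscillation turns (1.1) into
$$A_t=(1+i\alpha)\big[\Delta A+(1+iq)(1-|A|^2)A-iqk^2A\big]. \tag{1.3}$$

An *$n$-armed spiral* is a smooth stationary solution $U=f(r)e^{i(n\theta+\chi(r))}$ of (1.3) with $q,k>0$, $\chi(0)=0$ and $f>0$ for $r>0$, such that $v=\chi'$ satisfies $(f,f',v)\to(\sqrt{1-k^2},0,-k)$ as $r\to\infty$. It corresponds to a rigidly rotating solution of (1.1). The profile equations are
$$f''+\frac{f'}r-\frac{n^2}{r^2}f+(1-f^2-v^2)f=0,\qquad (rf^2v)'=-qrf^2(1-k^2-f^2). \tag{1.4}$$
For $g=(\vartheta,x_0)\in\mathbb R\times\mathbb R^2$, the function $U_g=e^{i\vartheta}U(\cdot-x_0)$ is also stationary.

### Previous results

Kopell and Howard [KH] proved that spirals exist for small $q$. Hagan [H] derived their wavenumber formally, and argued that one-armed spirals are stable and multi-armed ones unstable. Aguareles, Baldomá and Seara proved his wavenumber formula. We use the following part of their theorem.

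**Fact 1** ([ABS, Theorem 2.5 of the arXiv version]). *For each $n\ge1$ and small $q>0$ there is an $n$-armed spiral with $f$ increasing and $qk\asymp e^{-\pi/(2nq)}$.*

For $q=k=0$ the spiral degenerates to the vortex $U_0=f_0(r)e^{in\theta}$, whose increasing profile $f_0$, with $f_0(\infty)=1$, is unique [CEQ]. That problem is variational, with Hessian
$$Q_0(W)=\int|\nabla W|^2-(1-f_0^2)|W|^2+2\big(\operatorname{Re}\bar U_0W\big)^2 .$$

**Fact 2** ([DFK]). *For $n=1$, $Q_0\ge0$ on the space where its three terms are integrable, and it vanishes exactly on the span of $\partial_1U_0$ and $\partial_2U_0$.*

**Fact 3** ([M], [OS]). *For $n\ge2$, $Q_0$ takes negative values on $H^1(\mathbb R^2)$.*

For $q\neq0$ there is no variational structure, and the essential spectrum in unweighted spaces reaches the imaginary axis. The closest results are these.

- Sandstede and Scheel [SS] determined essential spectra and Fredholm properties of general spirals, also in exponentially weighted spaces. This leaves open whether a given spiral has unstable eigenvalues.
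- In one space dimension, Beck, Nguyen, Sandstede and Zumbrun [BNSZ1, BNSZ2] proved nonlinear stability of sources against localized perturbations, assuming spectral stability.
- Stability against bounded perturbations is known for one-dimensional wave trains [HRS, R].

To my knowledge, neither spectral nor nonlinear stability has been proved before for a planar spiral with $k\ne0$, in (1.1) or in any other reaction–diffusion system.

### New results

Call $U$ *nonlinearly stable* if there are $\delta_0,c,C>0$ with the following property. Whenever $\delta:=\|A(0)-U\|_{L^\infty}\le\delta_0$, the solution of (1.3) is global,
$$\sup_{t\ge0}\|A(t)-U\|_{L^\infty}\le C\delta, \tag{1.5}$$
and there is $g$ with $|g|\le C\delta$ such that, for $t\ge1$,
$$\sup_{|x|\le ct}|A(t)-U_g|\le C\delta e^{-ct}, \tag{1.6}$$
$$\big\||A(t)|-|U_g|\big\|_{L^\infty}+\Big\|\frac{\nabla A(t)}{A(t)}-\frac{\nabla U_g}{U_g}\Big\|_{L^\infty(|x|\ge3)}\le C\delta\,t^{-1/2}. \tag{1.7}$$
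So a shifted spiral takes over a linearly expanding disc, while the amplitude and the local wave vector converge uniformly.

**Theorem A.** *Let $\alpha\in\mathbb R$ and $n\ge1$. There is $q_0>0$ such that for $0<q<q_0$ the spiral of Fact 1 has the following properties.*

1. *If $n=1$, it is nonlinearly stable.*
2. *If $n\ge2$, it is orbitally unstable: there are solutions starting arbitrarily close to $U$ that leave a fixed $L^\infty$-neighbourhood of $\{U_g\}$.*

Part 1 follows from two further theorems. Let $\mathcal L$ be the linearization of (1.3) at $U$. Its kernel contains $iU,\partial_1U,\partial_2U$. The linearization at the wave train emitted in the direction $\nu\in S^1$, acting on relative perturbations $z$, is
$$\mathcal A_\nu z=(1+i\alpha)\big[\Delta z-2ik\,\nu\cdot\nabla z-2(1+iq)(1-k^2)\operatorname{Re}z\big].$$
Both operators are real-linear, and spectra refer to their complexifications. *Spectral stability* means the following two conditions.

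**(S1)** There is a smooth positive $h\in L^2(\mathbb R^2)$, with $\nabla\log h$ and $\nabla^2\log h$ bounded, and there is $\kappa>0$, such that the spectrum of $\mathcal L$ on $X=L^2(h^2dx)$ meets $\{\operatorname{Re}\lambda\ge-2\kappa\}$ only in the eigenvalue $0$, which has algebraic multiplicity three.

**(S2)** For some $c>0$, the eigenvalues of the Fourier symbol of $\mathcal A_\nu$ satisfy $\operatorname{Re}\lambda\le-c|\xi|^2$ for all $\xi\in\mathbb R^2$.

**Theorem B.** *For fixed $\alpha$ and small $q>0$, the one-armed spiral of Fact 1 satisfies* (S1), *with $h=e^{q\chi}$, and* (S2).

**Theorem C.** *Every spiral that satisfies* (S1) *and* (S2) *is nonlinearly stable. No smallness of $q$ is required.*

We do not obtain an explicit $q_0$, and we do not verify (S1) for large $q$.

The main difficulty in Theorem B is that the relevant spectral scale $(qk)^2$ is exponentially small, while the non-selfadjoint terms have size $q$. In the translation mode we show that an unstable eigenvalue would force $\int_1^R r^{2iq}\,dr/r$ to nearly cancel for some large $R\le1/(qk)$. Cancellation first occurs at $q\log R=\pi$, and Fact 1 gives $q\log R\le\pi/2+o(1)$. The exponent in Hagan's formula is therefore used in an essential way.

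Theorem C combines weighted decay near the core, large-scale derivative estimates in the far field, and a maximum principle for a corrected phase. The idea of pairing a weighted with an unweighted norm goes back to Pego and Weinstein [PW]. The weight $e^{q\chi}$ is the Cole–Hopf variable of Hagan's formal analysis.

**Notation.** We write $\langle r\rangle=1+r$, and $B_s$ for the disc of radius $s$ about $0$. We fix smooth cutoffs $\eta_s(r)=\eta_1(r/s)$, equal to $1$ on $B_s$ and $0$ outside $B_{2s}$. In §§2–4, constants may depend on $\alpha$ and $n$ but not on $q$, and $o(1)$ refers to $q\to0$.

## 2. The profile

For the spirals of Fact 1 put
$$\varepsilon=qk,\quad \ell=\frac{f'}f\ge0,\quad h=e^{q\chi},\quad\rho=f^2h^2,\quad\omega=k+\frac{\log(2+r)}{1+r},\quad\|\phi\|^2=\int\rho|\phi|^2dx .$$
A subscript, as in $\|\phi\|_{B_s}$, restricts the integral. Note that $q\log(1/\varepsilon)=\pi/(2n)+O(q)$.

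**Lemma 2.1.** *As $q\to0$, $U\to U_0$ in $C^\infty_{\rm loc}$ and $f\to f_0$ uniformly. We have $f\asymp\min(r,1)^n$, and $\ell+r|\ell'|\le C/r$ for $r\le1$. Moreover $v\le0$ and*
$$|v|\le Cq\min(r,1),\qquad|v|\le C\omega,\qquad q|v|\le C(\varepsilon+1/r), \tag{2.1}$$
$$1-f^2+|v'|\le C\omega^2,\qquad\ell+|\ell'|\le C\omega^3\qquad(r\ge1). \tag{2.2}$$
*These bounds also hold for $q=0$, with $k=v=0$.*

*Proof.* Since $f$ increases to $\sqrt{1-k^2}$, (1.4) gives $0\le-v\le qr/2$. By elliptic estimates, subsequences of $U$ converge in $C^\infty_{\rm loc}$ to a solution $\tilde fe^{in\theta}$ of the $q=0$ equation, with $\tilde f$ nondecreasing and $0\le\tilde f\le1$.

If $\tilde f\equiv0$, then $f$ would be a positive solution of $f''+f'/r+Vf=0$ with $V\ge1/2$ on arbitrarily long intervals, contrary to Sturm's theorem. Hence $\tilde f(\infty)=1$ and $\tilde f=f_0$. Monotonicity makes the convergence uniform. The bounds near $0$ follow from the smooth convergence of $fe^{i\chi}/r^n$ to $f_0/r^n>0$.

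Put $\sigma=1+q^2$, $y=|v|+q\ell$ and $Y=ry/n$. Eliminating $1-f^2$ from (1.4) gives the exact Riccati equation
$$y'+\frac yr=q\Big(y^2+\frac{n^2}{r^2}-k^2\Big)-\sigma\ell(2y-q\ell),\qquad 0\le 2y-q\ell\le2y. \tag{2.3}$$
Thus $(\arctan Y)'\le nq/r$. Since $Y(1)=O(q)$,
$$\arctan Y\le nq\log r+C_0q\qquad(r\ge1). \tag{2.4}$$
Next, $\tilde y=f^{2\sigma}y$ satisfies $\tilde y'\ge-\tilde y/r+q\tilde y^2-qk^2$. If $\tilde y>k+1/(qr)$ at some point, then $\tilde y$ increases from there on, contradicting $\lim\tilde y\le k$. Hence
$$y\le C\big(k+1/(qr)\big)\qquad(r\ge1). \tag{2.5}$$
To get (2.1), use (2.4) for $1\le r\le\varepsilon^{-1/2}$, where it gives $Y\le Cq\log(2+r)$. For larger $r$ use (2.5) and $1/q\le C\log r$.

For (2.2), write
$$-\Delta(1-f)+f(1+f)(1-f)=f(n^2r^{-2}+v^2).$$
Outside a fixed disc the potential is at least $1$, and $\phi_j=k^j+(\log r/r)^j\asymp\omega^j$ satisfies $|\Delta\phi_j|\le\phi_j/2$ for $j=2,3$. Comparison gives $1-f\le C\omega^2$. Interpolation on unit intervals gives $|f'|\le C\omega^2$, and then (1.4) gives $|v'|\le C\omega^2$. Finally,
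$$-\Delta f'+\Big(3f^2-1+v^2+\frac{n^2+1}{r^2}\Big)f'=f\Big(\frac{2n^2}{r^3}-2vv'\Big)=O(\omega^3),$$
and the same argument gives $|f'|+|f''|\le C\omega^3$. ∎

**Lemma 2.2.** *Let $n=1$.*

(a) *$h(1+r|v|)\le Ce^{-c\varepsilon r}$, and $h\omega^j\le C_j\big(\log(2+r)/\langle r\rangle\big)^j$ for $j\geq 1$. For $r\le2/\varepsilon$ we have $\omega\le C\log(2+r)/\langle r\rangle$.*

(b) *$h(1-irv)=r^{iq}+o(1)$, uniformly on $1\le r\le1/k$.*

(c) *If $\|\phi\|+\|\nabla\phi\|<\infty$ and $\phi=0$ on $B_1$, then*
$$\varepsilon^2\|\phi\|^2\le2\|\phi_r\|^2+Cq^2\|\phi/r\|^2 .$$

(d) *$\|1\|\ge cq/\varepsilon$. There is $R_0\asymp1/\varepsilon$ such that smooth radial $\phi$ with $\|\phi\|<\infty$ and $\phi(R_0)=0$ satisfy*
$$\varepsilon\|\phi\|+q\|\omega^2\phi\|\le C\|\phi_r\| .$$

*Proof.* (a), (b). Let $\Xi=h(1+iY)$, so that $\Xi(1)=1+O(q)$. From (2.3) and $h'/h=-qy+q^2\ell$,
$$\frac{\Xi'}\Xi=\frac{iq}r-\frac{iqk^2r}{1+iY}+O\big(\ell\,(q^2+\min(1,Y))\big).$$
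The last term has integral $o(1)$ over $[1,\infty)$, because $Y\to0$ locally uniformly and $\int_s^\infty\ell\le-\log f(s)$. The middle term has integral $O(q)$ over $[1,1/k]$, and $Y-r|v|=qr\ell=O(q)$ there. This proves (b).

The middle term has real part $-qk^2rY/(1+Y^2)\le0$, so $|\Xi|\le C$ on $[1,\infty)$. Since $q\log(1/k)\to\pi/2$, (b) shows that $r|v|$ tends to infinity at $r=1/k$. As $rf^2|v|$ is increasing, this and (2.5) give $1\le Y\le Ckr$ for $r\ge1/\varepsilon$. There the real part is at most $-c\varepsilon$, which proves the first bound in (a). The others follow from $kr\le C(1+\varepsilon r)\log(2+r)$, which is checked separately for $r\le\varepsilon^{-1/2}$ and $r\ge\varepsilon^{-1/2}$.

(c) By (2.3), $\operatorname{div}(\rho ye_r)=-q\rho(k^2+y^2-r^{-2}-\sigma\ell^2)$. Hence
$$q^2\int\rho(k^2+y^2-r^{-2}-\sigma\ell^2)|\phi|^2=2q\operatorname{Re}\int\rho y\bar\phi\phi_r\le q^2\|y\phi\|^2+\|\phi_r\|^2 .$$
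Now use $\ell^2\le C(r^{-2}+k^6)$.

(d) Define $R_0$ by $q\log R_0+C_0q=\pi/2-2q$. On $[1,R_0]$, (2.4) gives $2qr|v|\le1$ and $h\ge c\cos(q\log r+C_0q)\ge cq$. Therefore $\|1\|\ge cq/\varepsilon$ and $\int_1^{R_0}dr/(r\rho)\le Cq^{-2}$. The latter gives $|\phi|\le Cq^{-1}\|\phi_r\|$ on $[1,R_0]$.

Also $(r^2\rho)'\ge r\rho$ on $[0,R_0]$. Integration by parts then gives, for radial $\psi$,
$$\|\psi\|_{B_s}\le2\|r\psi_r\|_{B_s}\qquad\text{if }\psi(s)=0,\ s\le R_0. \tag{2.6}$$
The bound on $\varepsilon\|\phi\|$ follows from (2.6) inside $B_{R_0}$ and from (c) outside. For $q\|\omega^2\phi\|$, use the pointwise bound and $\|\omega^2\|\le C$ on $[1,R_0]$, apply (2.6) to $\phi-\phi(1)$ on $B_1$, and use $q\omega^2\le C\varepsilon$ for $r\ge R_0$. ∎

## 3. The quadratic form

In this section either $n=1$ and $q$ is small, or $q=0$ and $n$ is arbitrary.

Write a perturbation as $w=Uz$ with $z=a+ib$, and put $W=e^{-i\chi}w$. Identify $z$ with $(a,b)$, set $J(a,b)=(-b,a)$ and $\Pi(a,b)=(a,0)$, and then allow $a,b$ to be complex. Until the end of §4, $i$ is the imaginary unit of this complexification. Thus $W=fe^{n\theta J}z$ and $\|w\|_X=\|z\|$. The inner product of $\|\cdot\|$ is $\langle\cdot,\cdot\rangle$.

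Direct computation gives
$$U^{-1}\mathcal L(Uz)=(1+\alpha J)\Big[\Delta z+2(\ell+vJ)z_r+\frac{2n}{r^2}Jz_\theta-2f^2(1+qJ)\Pi z\Big]=(1+\alpha J)(1+qJ)Tz,$$
where
$$T=S\Big(\Delta_\rho+\frac{2n}{r^2}J\partial_\theta\Big)+2vJ\partial_r-2f^2\Pi,\qquad S=(1+qJ)^{-1},\qquad\Delta_\rho=\rho^{-1}\operatorname{div}\rho\nabla. \tag{3.1}$$
By (1.2), $\mathcal L$ is conjugate to a positive multiple of $M^{-1}T$, where $M=1-\beta J$. The number $\langle Mz,z\rangle$ has real part $\|z\|^2$ and argument at most $\arctan|\beta|$ in modulus. Hence
$$|s+\lambda\langle Mz,z\rangle|\ge c\,(s+|\lambda|\|z\|^2)\qquad(s\ge0,\ \operatorname{Re}\lambda\ge0). \tag{3.2}$$

The operators $T$ and $M$ preserve each *mode* $m\in\mathbb Z$, meaning the functions $e^{im\theta}(a(r),b(r))$. Call $z$ *mean-free* if its mode $0$ vanishes. Define
$$\|z\|_E^2=\int h^2\big(|\nabla W|^2+\langle r\rangle^{-2}|W|^2+f^4|a|^2\big),$$
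and let $\|z\|_{E,s}^2$ be the same integral over $B_s$. For $r\ge1$ the integrand is comparable to $\rho(|\nabla z|^2+r^{-2}|z|^2+|a|^2)$. Lemma 2.2(c), applied to $(1-\eta_1)z$, gives
$$\varepsilon\|z\|\le C\|z\|_E. \tag{3.3}$$
So for fixed $q>0$, $\|z\|_E$ is equivalent to the $H^1(h^2dx)$ norm of $w$.

Let $\mathcal V=1-f^2-v^2-2qv\ell$. It is bounded, and by (1.4) and (2.2) it equals $n^2r^{-2}+O(\omega^3)$ for $r\ge1$. Put
$$\mathfrak d=\rho^{-1}\operatorname{div}(\rho ve_r)=q(2v^2+k^2+f^2-1)=O(q\omega^2).$$
Integration by parts shows that $\mathcal B(z):=-\langle Tz,z\rangle$ equals
$$\int h^2\big(S\nabla W\cdot\nabla\overline W-\mathcal V\,SW\cdot\overline W+2f^4|a|^2\big)+2\int\rho\big(va\bar b_r+vb_r\bar a+\mathfrak d\,a\bar b\big).$$
Let $Q(z)$ be the first integral with $S$ replaced by the identity, and $Q_s(z)$ its part over $B_s$. For $q=0$, $Q$ is the Hermitian extension of $Q_0$. In mode $0$,
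$$Q(z)=\int\rho\big(|z_r|^2+2f^2|a|^2\big)\ge0. \tag{3.4}$$

**Lemma 3.1.** *For all $z$,*
$$|\mathcal B(z)-Q(z)|\le Cq\|z\|_E^2,\qquad Q(z)\ge c\|z\|_E^2-C\|z/\langle r\rangle\|^2. \tag{3.5}$$
*There is $r_0$ such that, for mean-free $z$ and $s\ge r_0$,*
$$Q(z)\ge Q_s(z)+c\big(\|z\|_E^2-\|z\|_{E,s}^2\big)-o(1)\|z\|_E^2. \tag{3.6}$$
*For $q=0$ the last term is absent.*

*Proof.* The first bound follows from $S=1+O(q)$, (2.1), (3.3) and $|\mathfrak d|\le Cq(\langle r\rangle^{-1}+\varepsilon)$. On $B_1$ use $|v|\le Cqr$ and $f|z_r|\le|\nabla W|+C|W|/r$.

On each circle,
$$\int\big(|z_\theta+nJz|^2-n^2|z|^2\big)d\theta=\int\big(|z_\theta|^2+4n\operatorname{Re}b_\theta\bar a\big)d\theta\ge\int\big(\tfrac12|z_\theta|^2-8n^2|a|^2\big)d\theta .$$
So on large circles the integral of the density of $Q$ is at least that of
$$\rho\big[c(|\nabla z|^2+|a|^2)-C(r^{-5/2}+k^3)|z|^2\big].$$
By (3.3), $k^3\|z\|^2=o(1)\|z\|_E^2$. This gives the second bound in (3.5). For mean-free $z$, the inequality $\int|z|^2d\theta\le\int|z_\theta|^2d\theta$ gives (3.6). ∎

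From now until the end of §4, $n=1$. Put $\Lambda(z)=\int_{B_1}W\,dx\in\mathbb C^2$. This functional vanishes on all modes except $\pm1$, and has rank one on each of those. For $q=0$ it takes the values $\pi f_0(1)(1,0)$ and $\pi f_0(1)(0,1)$ on $W=\partial_1U_0$ and $W=\partial_2U_0$.

**Lemma 3.2.** *For mean-free $z$, $Q(z)\ge-o(1)\|z\|_E^2$. If also $\Lambda(z)=0$, and $\operatorname{Re}\lambda\ge0$, then for small $q\ge0$*
$$\|z\|_E^2+|\lambda|\|z\|^2\le C\,|\mathcal B(z)+\lambda\langle Mz,z\rangle|. \tag{3.7}$$

*Proof.* Take $q_j\to0$ (with $q_j=0$ allowed) and mean-free $z_j$ with $\|z_j\|_E=1$. Along a subsequence $W_j\to W$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, and $W$ lies in the complexified space of Fact 2. Letting $j\to\infty$ and then $s\to\infty$ in (3.6) gives
$$0\le Q_0(W)\le\liminf Q(z_j).$$
This proves the first claim.

Suppose also that $\Lambda(z_j)=0$ and $Q(z_j)\to0$. Then $W=0$ by Fact 2. But (3.6) with $s=r_0$ gives $Q(z_j)\ge c-C\|z_j\|^2_{B_{r_0}}\to c>0$, a contradiction. So $Q\ge c\|\cdot\|_E^2$ on mean-free functions with $\Lambda=0$. Now (3.7) follows from (3.2) and (3.5). ∎

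We also need a local version. If $z$ is mean-free, $\Lambda(z)=0$, $\operatorname{Re}\lambda\ge0$ and $s\ge1$, then
$$\|z\|_{E,s}\le Cs^{-1}\|z\|_{B_{2s}}+C\|\langle r\rangle(T-\lambda M)z\|_{B_{2s}}. \tag{3.8}$$
Indeed, with $\eta=\eta_s$,
$$\langle T(\eta z)-\eta Tz,\eta z\rangle=\int\rho\big[\eta\eta'(Sz_r\cdot\bar z-Sz\cdot\bar z_r)-\eta'^2Sz\cdot\bar z+2v\eta\eta'Jz\cdot\bar z\big].$$
Since $|Jz\cdot\bar z|\le2|a||b|$, this is bounded by $C\|\eta'z\|(\|\eta'z\|+\|\eta z\|_E)$. Applying (3.7) to $\eta z$ gives (3.8).

## 4. Proof of Theorem B

### 4.1 Reduction to two modes

The operator $h\mathcal Lh^{-1}$ is $(1+\alpha J)\Delta$ plus lower-order terms with bounded coefficients, so $\mathcal L$ is sectorial on $X$.

Let $\operatorname{Re}\lambda\ge0$. By (3.2), (3.5) and Lax–Milgram, $-T+\lambda M+C\langle r\rangle^{-2}$ is an isomorphism from the form domain to its dual. Its last term is compact. Hence $T-\lambda M$ is Fredholm of index zero. By (3.7), it has no kernel in the modes $|m|\ge2$.

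Any eigenvalue with $\operatorname{Re}\lambda\ge0$ satisfies
$$\lambda=o(1). \tag{4.1}$$
To see this, take an eigenfunction in a single mode. Then (3.2), (3.4), (3.5) and Lemma 3.2 give $\max(Q(z),0)+|\lambda|\|z\|^2\le o(1)\|z\|_E^2$. The second bound in (3.5) now gives $\|z\|_E\le C\|z\|$, and (4.1) follows.

The symmetries give the kernel elements
$$z_0=(0,1),\qquad z_1=e^{i\theta}(a_1,b_1),\qquad\overline{z_1},\qquad\text{where }a_1=\ell,\quad b_1=v+\frac ir .$$

**Proposition 4.1.** *Let $q>0$ be small, $\operatorname{Re}\lambda\ge0$ and $m\in\{0,1\}$. If $z$ is in mode $m$, $\|z\|_E<\infty$ and $(T-\lambda M)z=\mu Mz_m$ for some $\mu\in\mathbb C$, then $z\in\mathbb Cz_m$.*

Mode $-1$ follows by conjugation. The proposition excludes nonzero eigenvalues in $\operatorname{Re}\lambda\ge0$, further kernel elements, and Jordan chains. By analytic Fredholm theory $0$ is then isolated in the spectrum, and sectoriality gives the gap in (S1).

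In proving the proposition we may assume (4.1): if $\lambda\ne0$ and $z\notin\mathbb Cz_m$, then $z+\mu z_m/\lambda$ is an eigenfunction. By elliptic regularity, $W$ is smooth.

### 4.2 Mode 0

Subtract a multiple of $z_0$, changing $\mu$, so that $\langle Mz_0,z\rangle=0$. This says $\int\rho(b+\beta a)=0$, and it gives $\mathcal B(z)+\lambda\langle Mz,z\rangle=0$. Let $G^2=Q(z)$ as in (3.4). By (2.6) applied to $\eta_1a$,
$$\|a\|^2\le C\int\rho\big(|a_r|^2+2f^2|a|^2\big)\le CG^2. \tag{4.2}$$

Write $b=\phi+b(R_0)$. By Lemma 2.2(d), $|b(R_0)|\,\|1\|\le\|\phi\|+C\|a\|\le CG/\varepsilon$, so $|b(R_0)|\le CG/q$. The same lemma and $\|\omega^2\|\le C$ then give $\|\mathfrak d\,b\|\le CG$. Therefore
$$\mathcal B(z)=\int\rho\big(Sz_r\cdot\bar z_r+2f^2|a|^2\big)+O(\|a\|G)=(1+O(q))G^2+O(\|a\|G).$$
By (3.2),
$$G^2+|\lambda|\|z\|^2\le C\|a\|^2. \tag{4.3}$$

Next test the equation with $z_0$. Since $\langle Tz,z_0\rangle=2\int\rho va_r$, we get $|\mu|\,\|1\|\le C(qG+|\lambda|\|z\|)$. Finally test it with $(a,0)$:
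$$\int\rho\big(|a_r|^2+2f^2|a|^2\big)\le CqG^2+C\big(|\lambda|\|z\|+|\mu|\|1\|\big)\|a\|.$$
With (4.2) and (4.3) this gives $\|a\|^2\le C(q+|\lambda|^{1/2})\|a\|^2$. By (4.1), $a=0$. Then $G=0$, so $z\in\mathbb Cz_0$.

### 4.3 Mode 1

By Lemma 2.1, $\Lambda(z_1)\neq0$ for small $q$, so we may assume $\Lambda(z)=0$. If $\mu=0$, then $z=0$ by (3.7). It remains to derive a contradiction from
$$(T-\lambda M)z=Mz_1,\qquad\Lambda(z)=0,$$
holding along a sequence $q\to0$, $\lambda\to0$.

Set $R=\min(|\lambda|^{-1/2},\varepsilon^{-1})$, so that $R\to\infty$. We distinguish two cases.

- If $|\lambda|>\varepsilon^2$, put $\eta=\eta_R$, $\psi=\eta z_1$, $u=z+\lambda^{-1}(1-\eta)z_1$ and $F=\lambda^{-1}T\psi$.
- If $|\lambda|\le\varepsilon^2$, put $\eta=1$, $\psi=z_1$, $u=z$ and $F=0$.

In both cases
$$(T-\lambda M)u=M\psi-F,\qquad\Lambda(u)=0. \tag{4.4}$$

Identify functions in mode 1 with their radial coefficients, and introduce the *bilinear* pairings
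$$\{z,\tilde z\}=a\tilde a-b\tilde b,\qquad[z,\tilde z]=\int_0^\infty\{z,\tilde z\}\,\rho\,r\,dr .$$
The matrices $J,\Pi,S,SJ$ are symmetric for $\{\cdot,\cdot\}$. So every term of $T$ except $2vJ\partial_r$ is symmetric, and
$$[Tu,\psi]=[u,T\psi]-[u,K],\qquad K=4vJ\psi'+2\mathfrak d\,J\psi. \tag{4.5}$$
There is no boundary term at $0$, because $fu$, $f\psi$ and their radial derivatives are bounded there.

**Step 1: global bounds.** By Lemmas 2.1 and 2.2(a),
$$fh|z_1|\le C\langle r\rangle^{-1}e^{-c\varepsilon r},\qquad\text{hence}\qquad\|\langle r\rangle\psi\|\le CR. \tag{4.6}$$
We claim that, for $\tilde z$ in mode 1,
$$|\langle T\psi,\tilde z\rangle|+|[T\psi,\tilde z]|\le CR^{-1}\|\tilde z\|_E,\qquad|[T\psi,\psi]|\le CR^{-2}. \tag{4.7}$$
In the second case $T\psi=0$. In the first,
$$T\psi=S\big(2\eta'z_1'+(\Delta_\rho\eta)z_1\big)+2v\eta'Jz_1$$
is supported in $R\le r\le2R$. On this annulus $|\Delta_\rho\eta|\le CR^{-2}$, and the norms of $z_1$ and $ra_1$ are bounded. The first claim follows on moving the derivative off $z_1$ by parts. The second follows from
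$$[T\psi,\psi]=-\int\big(\eta'^2\{Sz_1,z_1\}+4v\eta\eta'a_1b_1\big)\rho\,r\,dr .$$

Since $|\lambda|=R^{-2}$ whenever $F\neq0$, (3.7), (4.4), (4.6) and (4.7) give
$$\|u\|_E\le CR. \tag{4.8}$$

**Step 2: a bound independent of $R$.** We claim
$$\|u\|_{E,s}\le Cs^{3/2}\qquad(s\ge1). \tag{4.9}$$
Let $\Sigma=\sup_{s\ge1}s^{-5/2}\|u\|_{B_s}$. For $s\ge R^{2/3}$, (4.8) gives both (4.9) and $\|u\|_{B_s}\le Cs^{5/2}$. For smaller $s$, (3.8) and (4.6) give $\|u\|_{E,s}\le C(1+\Sigma)s^{3/2}$. So it suffices to bound $\Sigma$.

Suppose $\Sigma\to\infty$ along a subsequence, and choose $s_*\le R^{2/3}$ with $\|u\|_{B_{s_*}}\ge\frac12\Sigma s_*^{5/2}$.

*Case 1: $s_*$ stays bounded.* A subsequence of $u/\Sigma$ converges locally to a nonzero solution $\hat u=e^{i\theta}(a,b)$ of $T\hat u=0$ with $q=0$. It satisfies $\Lambda(\hat u)=0$ and $\|\hat u\|_{E,s}\le Cs^{3/2}$.

At $q=0$ the Wronskian $rf_0^2(\{\hat u',z_1\}-\{\hat u,z_1'\})$ is constant, and it vanishes at $0$. As $b_1=i/r$, this and (2.2) give, for $r\geq1$,
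$$|(rb)'|=r^2|a'a_1-aa_1'|\le Cr^{-3/4}(|a|+|a'|).$$
By Cauchy–Schwarz, $\int_s^{2s}(|a|+|a'|)dr\le C\|\hat u\|_{E,2s}$. Hence $|rb|\le Cr^{3/4}$ and $\|b\|_{B_s}\le Cs^{3/4}$. Now (3.8) yields
$$\|\hat u\|_{E,s}\le Cs^{-1/4}+Cs^{-1}\|\hat u\|_{E,2s}.$$
Applying this twice gives $\|\hat u\|_{E,s}\le Cs^{-1/4}$. So $\hat u=0$, a contradiction.

*Case 2: $s_*\to\infty$.* Put $u_*(x)=(a_*,b_*)(x)=u(s_*x)/(\Sigma s_*^{3/2})$. Since $s_*\le\varepsilon^{-2/3}$, Lemma 2.2(b) gives $\rho\asymp1$ and $r|v|\le C$ on $1\le r\le Ls_*$, for each fixed $L$ and small $q$. Thus $u_*$ is bounded in $H^1_{\rm loc}(\mathbb R^2\setminus0)$, and $a_*=O(1/s_*)$ in $L^2_{\rm loc}(\mathbb R^2\setminus0)$. A subsequence converges to some $(0,\hat b)$.

Pass to the limit of distributions in the second component of the rescaled equation (4.4), which does not contain $\Pi$. On compact subsets of $\mathbb R^2\setminus0$, the coefficients $s_*\ell$, $s_*qv$, $s_*^2\lambda$ and the source tend to zero. The term $2s_*v\,\partial_ra_*$ tends to zero after an integration by parts, since $s_*^2v'=O(\log^2s_*)$. Hence $\Delta\hat b=0$, and $\hat b=(C_1r+C_2/r)e^{i\theta}$.

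The definition of $\Sigma$ gives
$$\int_{B_L}\rho(s_*x)|u_*|^2dx\le L^5\qquad(L\ge1/s_*).$$
So $\int_{B_L}|\hat b|^2\le CL^5$ for all small $L$, which forces $C_1=C_2=0$. On the other hand, the displayed integral is at least $1/4$ for $L=1$, and the same bound prevents concentration at the origin. So $\hat b\ne0$. This contradiction proves (4.9).

**Step 3: the contradiction.** Pair (4.4) with $\psi$ and use (4.5):
$$[M\psi,\psi]=[u,T\psi]-\lambda[Mu,\psi]+[F,\psi]-[u,K].$$
The first three terms on the right are $O(1)$, by (4.6)–(4.8) and $|\lambda|R^2\le1$.

For the last term, $f|K|\le C$ on $B_1$. For $r\ge1$, the first component of $K$ is $O(\omega^3)$ and the second is $O(\omega^4)$. By Lemma 2.2(a) and (4.9), the annulus $s\le r\le2s$ contributes at most
$$C\|u\|_{E,2s}\,s^{-2}\log^4(2+s)\le Cs^{-1/2}\log^4(2+s).$$
Summing over dyadic $s$ gives
$$[M\psi,\psi]=O(1). \tag{4.10}$$

We now compute the left side directly. The terms containing $a_1$, and the regions $r\le1$ and $r\ge R$, contribute $O(1)$. Since $-b_1^2=(1-irv)^2/r^2$ and $\int_1^R(1-f^2)\,dr/r\le C$,
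$$[M\psi,\psi]=\int_1^Rh^2(1-irv)^2\,\frac{dr}r+O(1)=\int_1^Rr^{2iq}\,\frac{dr}r+o(\log R).$$
Here we used Lemma 2.2(b) for $r\le1/k$. If $R>1/k$, the remaining range contributes $O(\log(1/q))=o(\log R)$.

Finally, $0<q\log R\le\pi/2+O(q)$ by Fact 1. Therefore
$$\Big|\int_1^Rr^{2iq}\,\frac{dr}r\Big|=\frac{\sin(q\log R)}q\ge c\log R\to\infty .$$
This contradicts (4.10). Proposition 4.1 and (S1) are proved.

### 4.4 The wave train

At $q=k=0$ the symbol of $\mathcal A_\nu$ is $-(1+\alpha J)(|\xi|^2+2\Pi)$. Its trace is $-2-2|\xi|^2$ and its determinant is $(1+\alpha^2)|\xi|^2(|\xi|^2+2)$. So both eigenvalues have negative real part for $\xi\ne0$. Near $\xi=0$ they are simple, and the critical one is $\lambda_c=-(1+\alpha^2)|\xi|^2+O(|\xi|^4)$.

For small $q$ and $k$ we still have $\lambda_c(0)=0$, and $\nabla\lambda_c(0)$ is purely imaginary because the operator is real. The Hessian of $\operatorname{Re}\lambda_c$ stays negative definite near $0$, which gives (S2) for small $\xi$. Continuity handles intermediate $\xi$. For large $\xi$, the Hermitian part of the symbol is at most $-|\xi|^2/2$. This proves Theorem B. ∎

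## 5. Proof of Theorem C

Now $U$ is a fixed spiral satisfying (S1) and (S2), and constants may depend on it. Again $i$ is the original imaginary unit.

### 5.1 Preliminaries

**The far field.** The vector $Z=(f,f',v)$ solves a system $Z'=\mathsf F(Z,1/r)$ and tends to an equilibrium $Z_\infty$. The linearization $\mathsf A$ there has characteristic polynomial
$$\mu^3-(2-6k^2)\mu+4qk(1-k^2),$$
which has no roots on the imaginary axis. The bounded functions $Z-Z_\infty$ and $Z'$ solve linear systems with matrices $\mathsf A+o(1)$ and forcing $O(r^{-1})$ and $O(r^{-2})$ respectively. By roughness of exponential dichotomies, $Z-Z_\infty=O(r^{-1})$ and $Z'=O(r^{-2})$. Differentiating the system shows that higher derivatives are also $O(r^{-2})$.

Let $\mathbf e(x)$ be a smooth vector field with $|\mathbf e|\le1$, equal to $x/|x|$ for $|x|\ge1$. We conclude that all derivatives of $U$ are bounded, and that for $r\ge1$
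$$\frac{\nabla U}U+ik\,\mathbf e\quad\text{and}\quad f^2-(1-k^2)\quad\text{are }O(r^{-1}),\text{ with all derivatives }O(r^{-2}). \tag{5.1}$$

**The wave-train kernel.** For $z=a+ib$ put $p=b-\beta a$. By (1.2), the equation $z_t=\mathcal A_\nu z$ has the form
$$\begin{aligned}p_t&=D\Delta p+d_1\Delta a-c_g\partial_\nu p+c_1\partial_\nu a,\\ a_t&=d_2\Delta p+d_3\Delta a+c_2\partial_\nu p+c_3\partial_\nu a-\gamma a,\end{aligned} \tag{5.2}$$
with real constants. Here $D=1+\alpha\beta>0$, $c_g=2Dqk$ and $\gamma=2(1-\alpha q)(1-k^2)>0$. The critical eigenvalue of the symbol is
$$\lambda_c(\xi)=-ic_g\,\nu\cdot\xi-D|\xi|^2-\gamma^{-1}c_1c_2(\nu\cdot\xi)^2+O(|\xi|^3).$$
So (S2) implies
$$D+\gamma^{-1}c_1c_2>0. \tag{5.3}$$

Write $\mathcal Dz=(\nabla z,a)$, and let $\Gamma_\nu(t,y)$ be the matrix kernel of $e^{t\mathcal A_\nu}$.

**Lemma 5.1.** *For $t>0$ and $\nu\in S^1$,*
$$\int\big(1+t^{-1/2}|y-c_gt\nu|\big)\,|\mathcal D\Gamma_\nu(t,y)|\,dy\le Ct^{-1/2}.$$

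*Proof.* The Fourier transform of $\mathcal D\Gamma_\nu(t,\cdot+c_gt\nu)$ is $\mathsf m=(i\xi,\Pi)\exp t(\hat{\mathcal A}_\nu(\xi)+ic_g\nu\cdot\xi)$. We claim
$$|\nabla_\xi^j\mathsf m|\le Ct^{(j-1)/2}e^{-ct|\xi|^2}\qquad(0\le j\le3).$$
Fix a small $\xi_0>0$. If $t\le1$ or $|\xi|\ge\xi_0$, the exponential is bounded by $Ce^{-ct|\xi|^2}$, by parabolicity and, on compact sets of nonzero $\xi$, by (S2). Differentiating with Duhamel's formula gives the claim. For $t\ge1$ the extra powers of $t$ are absorbed by $e^{-ct\xi_0^2}$.

If $t\ge1$ and $|\xi|\le\xi_0$, the exponential equals $e^{t(\lambda_c+ic_g\nu\cdot\xi)}\mathsf P(\xi)$, with $\mathsf P$ the smooth spectral projection, plus a term that is $O(e^{-ct})$ together with its derivatives. The function $\lambda_c+ic_g\nu\cdot\xi$ vanishes to second order at $0$ and has real part at most $-c|\xi|^2$. Also $\Pi\mathsf P(0)=0$. The claim follows.

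Now rescale by $\sqrt t$, and apply Plancherel's theorem and the planar inequality $\|(1+|y|)\phi\|_{L^1}\le C\|(1+|y|)^3\phi\|_{L^2}$. ∎

**The bootstrap.** Equation (1.3) is locally well posed in $L^\infty$, and solutions are smooth for $t>0$. Assume that
$$\|A(t)-U\|_\infty\le\delta_1\qquad(0\le t\le t_*),$$
where $\delta_1$ is a small constant and $0<\delta\le\delta_1$. We will show that $\|A(t)-U\|_\infty\le C\delta$ on $[0,t_*]$, with $C$ independent of $t_*$. For small $\delta$, global existence and (1.5) then follow by continuity.

Gronwall's inequality gives $\|A(t)-U\|_\infty\le Ce^{Ct}\delta$, so we may take $t_*\ge2$. Interior parabolic estimates give, for $t\ge1$,
$$|\nabla^j(A-U)(t,x)|\le C_j\|A-U\|_{L^2((t-1,t)\times(x+B_1))}. \tag{5.4}$$

### 5.2 Exponential convergence in a cone

Let $P$ be the Riesz projection of $\mathcal L$ on $X$ at $0$. By (S1) and sectoriality, its range is spanned by $iU,\partial_1U,\partial_2U$, and $\|e^{t\mathcal L}(1-P)\|\le Ce^{-2\kappa t}$. Note that $L^\infty\subset X$.

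By the inverse function theorem we may write $A=U_{g(t)}+w$ with $Pw=0$ and $|g|\le C\|A-U\|_X$. Since $U_g$ is stationary,
$$w_t+\partial_gU_g\,\dot g=\mathcal Lw+\mathcal N,\qquad|\mathcal N|\le C\delta_1|w|\ \text{ pointwise}.$$
Applying $P$ gives $|\dot g|\le C\delta_1\|w\|_X$. Applying $1-P$, Duhamel's formula and Gronwall's inequality give, for small $\delta_1$,
$$\|w(t)\|_X+|\dot g(t)|\le C\delta e^{-\kappa t}. \tag{5.5}$$
Thus $|g(t_*)|\le C\delta$ and $\|A(t)-U_{g(t_*)}\|_X\le C\delta e^{-\kappa t}$ on $[0,t_*]$.

Apply the inverse of the symmetry $g(t_*)$ to $A$. This changes $L^\infty$ distances to $U$ by $O(\delta)$ and $X$-norms by a bounded factor. So we may assume $\|A(t)-U\|_X\le C\delta e^{-\kappa t}$. Since $h\ge ce^{-C|x|}$, (5.4) yields $c_0>0$ such that
$$|\nabla^j(A-U)(t,x)|\le C\delta e^{-\kappa t/2}\qquad(j\le5,\ \ 1\le t\le t_*,\ \ |x|\le2+c_0t). \tag{5.6}$$
We call this region *the cone*.

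### 5.3 Decay of derivatives

Put
$$\Theta=\delta+\sup_{[0,t_*]}\|A-U\|_\infty\le C\delta_1,\qquad z=a+ib=(1-\eta_1)\log(A/U).$$
By (5.4), $\|\nabla^jz(t)\|_\infty\le C_j\Theta$ for $t\ge1$. Define $\mathcal R$ on all of $\mathbb R^2$ by
$$z_t=\mathcal A_{\mathbf e(x)}z+\mathcal R. \tag{5.7}$$
In the cone, $z$, $\mathcal R$ and the derivatives used below are $O(\delta e^{-\kappa t/2})$. Outside it,
$$\frac{\mathcal R}{1+i\alpha}=2\Big(\frac{\nabla U}U+ik\mathbf e\Big)\cdot\nabla z+\nabla z\cdot\nabla z-(1+iq)\big[f^2(e^{2a}-1)-2(1-k^2)a\big]. \tag{5.8}$$

**Lemma 5.2.** *If $\delta_1$ is small, then $\|\nabla^j\mathcal Dz(t)\|_\infty\le C\Theta\,t^{-(j+1)/2}$ for $j=0,1,2$ and $1\le t\le t_*$.*

*Proof.* For $1\le t'\le t_*$ let $N_{-1}=\Theta$ and
$$N_j=\Theta+\max_{0\le l\le j}\ \sup_{1\le t\le t'}t^{(l+1)/2}\|\nabla^l\mathcal Dz(t)\|_\infty .$$
These are continuous in $t'$, and $N_2\le C\Theta$ for $t'\le2$. It therefore suffices to show that $N_2\le1$ implies $N_2\le C\Theta$.

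Outside the cone, $1/r\le C/t$. The right side of (5.8) consists of terms at least linear in $\mathcal Dz$ with coefficients as in (5.1), and terms at least quadratic in $\mathcal Dz$ with constant coefficients. Together with (5.6), this gives
$$\|\nabla^j\mathcal R(t)\|_\infty\le CN_j\,t^{-(j+2)/2}\qquad(j\le2). \tag{5.9}$$

Fix $(t,x)$ outside the cone with $2\le t\le t'$. Let $0<\tau\le1/2$ satisfy $c_g\tau\le c_0/2$. Put $\nu=x/|x|$, and $x(s)=x-c_g(t-s)\nu$ for $(1-\tau)t\le s\le t$. Then $x(s)$ lies on the ray through $x$ and $|x(s)|\ge2+c_0t/2$. Consequently
$$|\mathbf e(y)-\nu|\le C|y-x(s)|/t\qquad\text{for all }y\in\mathbb R^2 .$$
Freezing the direction in (5.7) gives $(\partial_s-\mathcal A_\nu)\nabla^jz=F_j$, where
$$F_j=\nabla^j\big[\mathcal R-2ik(1+i\alpha)(\mathbf e-\nu)\cdot\nabla z\big].$$
Using (5.6), (5.9) and the bound $|\nabla^l\mathbf e|\le Ct^{-l}$ outside the cone, we find
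$$|F_j(s,y)|\le CN_j\,t^{-(j+2)/2}\big(1+t^{-1/2}|y-x(s)|\big).$$

Duhamel's formula on $[(1-\tau)t,t]$ and Lemma 5.1 now give
$$|\nabla^j\mathcal Dz(t,x)|\le C(\tau t)^{-1/2}N_{j-1}t^{-j/2}+C(\tau t)^{1/2}N_jt^{-(j+2)/2}.$$
Points in the cone, and times $t\le2$, contribute at most $C\Theta$ to $N_j$. Hence
$$N_j\le C\tau^{-1/2}N_{j-1}+C\tau^{1/2}N_j\qquad(j=0,1,2),$$
with $C$ independent of $\tau$. Fixing $\tau$ small gives $N_2\le C\Theta$. ∎

### 5.4 A maximum principle for the phase

By (1.2), the last term of (5.8) contributes to $\mathcal R$ a real multiple of $1+i\beta$. It therefore drops out of the equation for $p=\operatorname{Im}((1-i\beta)z)$. We have $(1-i\beta)(1+i\alpha)=D(1-iq)$ and $\nabla z=i\nabla p+(1+i\beta)\nabla a$. So Lemma 5.2, (5.1) and (5.6) give
$$\operatorname{Im}\big((1-i\beta)\mathcal R\big)=Dq|\nabla p|^2+O(\Theta t^{-3/2}).$$
By Lemma 5.2 and (5.9), the quantities $\nabla^2a$, $\nabla^3z$ and $\nabla\mathcal R$ are also $O(\Theta t^{-3/2})$, uniformly on $\mathbb R^2$.

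Let $\partial_{\mathbf e}=\mathbf e\cdot\nabla$, and define the corrected phase
$$\phi=p+\gamma^{-1}c_1\,\partial_{\mathbf e}a .$$
Then $\nabla(\phi-p)$ and $\nabla^2(\phi-p)$ are $O(\Theta t^{-3/2})$. Compute $\phi_t$ from (5.2) and (5.7). The term $c_1\partial_{\mathbf e}a$ cancels, and we obtain on all of $\mathbb R^2$
$$\phi_t=D\Delta\phi+\gamma^{-1}c_1c_2\,\partial_{\mathbf e}^2\phi+(Dq\nabla p-c_g\mathbf e)\cdot\nabla\phi+O(\Theta t^{-3/2}).$$
By (5.3), this is a real, scalar, uniformly parabolic equation with bounded coefficients and no zeroth-order term. The maximum principle for bounded solutions gives
$$\|\phi(t)\|_\infty\le\|\phi(t_0)\|_\infty+C\Theta t_0^{-1/2}\qquad(1\le t_0\le t\le t_*).$$

Now $\|z-i\phi\|_\infty\le C\Theta t^{-1/2}$ by Lemma 5.2, and $\|A-U\|_\infty\le C(\|z\|_\infty+\delta)$ by (5.6). Using the Gronwall bound and (5.4) up to time $t_0$, we get, for every $t_0\ge1$,
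$$\Theta\le Ce^{Ct_0}\delta+C\Theta\,t_0^{-1/2}.$$
Fixing $t_0$ large gives $\Theta\le C\delta$. This closes the bootstrap and proves (1.5).

By (5.5), $g(t)$ converges to some $g$ with $|g|\le C\delta$. Repeat the argument with $t_*=\infty$ and this $g$. Then (5.6) gives (1.6), and Lemma 5.2 with $j=0$, together with (5.6), gives (1.7). ∎

## 6. Proof of Theorem A

Part 1 follows from Theorems B and C. For part 2, let $n\ge2$ and work in unweighted $L^2$.

**An unstable eigenvalue at $q=0$.** Here $\mathcal L=(1+\alpha J)L_0$, where $L_0$ is the selfadjoint operator with form $-Q_0$. By (3.4), (3.6) and Rellich's theorem, $Q_0\ge0$ on a subspace of finite codimension. With Fact 3, the positive spectrum of $L_0$ is therefore finite and nonempty. Let $\mu>0$ be its smallest point.

Real solutions of $W_t=\mathcal LW$ satisfy
$$\frac d{dt}(L_0W,W)_{L^2}=2\|L_0W\|_{L^2}^2\ge2\mu\,(L_0W,W)_{L^2},\qquad(L_0W,W)_{L^2}\le\|W\|_{L^2}^2 .$$
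So some solution grows at least like $e^{\mu t}$. The semigroup is analytic, so $\mathcal L$ has spectrum in $\operatorname{Re}\lambda\ge\mu$. By (3.2) and (3.5), as in §4.1, $\mathcal L-\lambda$ is Fredholm of index zero for $\operatorname{Re}\lambda>0$. The spectrum there consists of isolated eigenvalues of finite multiplicity.

**Persistence.** By Lemma 2.1, $f\to f_0$ uniformly. Both $v$ and $\Delta\chi=-2\ell v-q(1-k^2-f^2)$ are uniformly $O(q)$. Hence $e^{-i\chi}\mathcal Le^{i\chi}\to(1+\alpha J)L_0$ in the norm of operators $H^2\to L^2$.

By stability of separated parts of the spectrum, for small $q$ the spectral bound $s$ of $\mathcal L$ is positive and is attained at an eigenvalue $\lambda$. Let $w_\lambda\in H^2$ be an eigenfunction. We also have $\|e^{t\mathcal L}\|_{H^2\to H^2}\le Ce^{3st/2}$.

**Nonlinear instability.** The perturbation $w=A-U$ solves $w_t=\mathcal Lw+\mathcal N(w)$, where $\mathcal N$ is smooth and at least quadratic on the algebra $H^2$. For $t_1$ sufficiently negative, the equation
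$$w(t)=\operatorname{Re}(e^{\lambda t}w_\lambda)+\int_{-\infty}^te^{(t-t')\mathcal L}\mathcal N(w(t'))\,dt'\qquad(t\le t_1)$$
is solved by contraction in the norm $\sup_{t\le t_1}e^{-st}\|w(t)\|_{H^2}$. Here the real part refers to the complexification. The integral is $O(e^{2st})$, so $U+w$ is a nonstationary solution that tends to $U$ in $L^\infty$ as $t\to-\infty$.

The set $\{U_g\}$ consists of stationary solutions and is closed in $L^\infty$. Hence $U+w(t_2)$ has positive distance from it for some $t_2$. The initial data $U+w(t)$, with $t\to-\infty$, prove orbital instability. ∎
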